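\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[One-sided eigenvalue rigidity]{One-sided eigenvalue rigidity for Anosov diffeomorphisms on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^3$ Anosov diffeomorphism of the two-torus is determined, up to smooth conjugacy, by the unstable eigenvalues of its periodic points alone, unless these are the eigenvalues of the linear model. The exponent is optimal: for every $r<3$, the stable and unstable eigenvalues of smooth maps close to an area-preserving one can be combined freely in a $C^r$ diffeomorphism. For every non-integer $1<r<3$, we characterise the Gibbs measures that are realised as the invariant area of a $C^r$ Anosov diffeomorphism. The rigidity theorem extends to transitive Anosov flows on three-manifolds, where the only exceptions have a transversely projective stable foliation.
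\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a hyperbolic automorphism $A$ of the torus $\T=\R^2/\Z^2$. A \emph{marked Anosov diffeomorphism} consists of
\begin{enumerate}
\item an Anosov diffeomorphism $f$ of $\T$ of class $C^{1+}$, that is, $C^{1+\eps}$ for some $\eps>0$; and
\item a homeomorphism $h_f$ of $\T$ such that $f\circ h_f=h_f\circ A$.
\end{enumerate}
Let $\cT$ be the set of all of them. Every $C^{1+}$ Anosov diffeomorphism of a closed surface arises in this way for some $A$ \cite{Franks,Newhouse}. Given a periodic point $p$ of $A$, of period $n(p)$, let $\lambda_{f,s}(p)<1<\lambda_{f,u}(p)$ be the moduli of the eigenvalues of $Df^{n(p)}$ at $h_f(p)$.

De la Llave, Marco and Moriy\'on \cite{Llave1,Llave2,MM} proved that the functions $\lambda_{f,s}$ and $\lambda_{f,u}$ together form a complete invariant. If they agree for two $C^k$ maps $f$ and $g$, with $k\geq2$, then the conjugacy $h_g\circ h_f^{-1}$ is $C^{k-\eps}$ for every $\eps>0$. It is $C^\infty$, or analytic, when the maps are. Cawley \cite{Cawley} asked which eigenvalues occur, and showed that in the class $C^{1+}$ the two functions are independent of each other. In the moduli spaces of Pinto and Rand \cite{PRhr,PRgeom}, which cover all hyperbolic basic sets on surfaces, this independence appears as a product of a stable and an unstable factor.

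These constructions produce maps of low smoothness. We show that the independence persists, near the area-preserving maps, in every class below $C^3$, and that in the class $C^3$ one factor determines the other.

\begin{theorem}[Rigidity]\label{rigidity}
Let $f,g\in\cT$ be $C^3$ and suppose that $\lambda_{f,u}=\lambda_{g,u}$. Then one of the following holds:
\begin{enumerate}
\item $\lambda_{f,s}=\lambda_{g,s}$, and so $f$ and $g$ are smoothly conjugate;
\item $\lambda_{f,u}=\lambda_{A,u}$.
\end{enumerate}
\end{theorem}

Equivalently, a conjugacy that carries the SRB measure of $f$ to that of $g$ is smooth, unless this measure has maximal entropy. The second alternative cannot be omitted. If $v_s$ is a stable eigenvector of $A$ and $V$ is a small smooth function, then $x\mapsto Ax+V(x)v_s$ has the unstable eigenvalues of $A$, while its stable eigenvalues vary with $V$.

\begin{theorem}[Flexibility]\label{flexibility}
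Let $r<3$, and let $f_0\in\cT$ be a $C^3$ map that preserves an area form. There is a $C^1$ neighbourhood of $f_0$ with the following property. For any two $C^3$ maps $f_s$ and $f_u$ in it, marked by structural stability, there is a $C^r$ map $g\in\cT$ with
$$\lambda_{g,s}=\lambda_{f_s,s}\qquad\text{and}\qquad\lambda_{g,u}=\lambda_{f_u,u}\ .$$
\end{theorem}

Choose $f_u$ with $\lambda_{f_u,u}\neq\lambda_{A,u}$, and $f_s$ with $\lambda_{f_s,s}\ne\lambda_{f_u,s}$. The pair $(f_u,g)$ then shows that Theorem \ref{rigidity} is false in the class $C^r$. Moreover, $g$ is not $C^1$ conjugate to any $C^3$ map.

The closest earlier work is that of Gogolev, Leguil and Rodriguez Hertz \cite{GLR}. They prove that two dissipative $C^\infty$ maps with the same Jacobians $\lambda_s\lambda_u$ are smoothly conjugate, with a version for $C^5$ maps under a pinching condition. They also find $C^{1+}$ maps that are not $C^1$ conjugate to any $C^3$ map. Their approach suspends the map under a smooth roof function, and the unstable Jacobian is in general not even $C^2$. The next theorem contains both their result on Jacobians, now for $C^3$ maps without pinching, and Theorem \ref{rigidity}.

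\begin{theorem}\label{product}
Let $t_s,t_u\in\R$ with $t_s+t_u\neq0$. Let $f,g\in\cT$ be $C^3$ and suppose that
$$\lambda_{f,s}^{t_s}\,\lambda_{f,u}^{t_u}=\lambda_{g,s}^{t_s}\,\lambda_{g,u}^{t_u}\ .$$
Then either $f$ and $g$ have the same stable and unstable eigenvalues, or this function has the form $p\mapsto c^{n(p)}$ for a constant $c$.
\end{theorem}

\subsection{Realisation of eigenvalues and Gibbs measures}

A \emph{rectangle} $R$ is a region of the universal cover bounded by two unstable segments $x_{00}x_{10}$, $x_{01}x_{11}$ and two stable segments $x_{00}x_{01}$, $x_{10}x_{11}$. For a function $V$ we put
$$\Box V(R)=V(x_{11})-V(x_{10})-V(x_{01})+V(x_{00})\ .$$
For $g\in\cT$ and $\iota\in\{s,u\}$, let $\phi^\iota=\log\|Dg|E^\iota\|$. The \emph{$\iota$-curvature} of $R$ is
\begin{equation}\label{curvsum}
\Delta^\iota(R)=\sum_{k\in\Z}\Box(\phi^\iota\circ g^k)(R)\ .
\end{equation}
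It depends only on the eigenvalues $\lambda_{g,\iota}$. We also put
$$\beta(g)=\inf_p\min\left\{\frac{|\log\lambda_{g,s}(p)|}{\log\lambda_{g,u}(p)},\frac{\log\lambda_{g,u}(p)}{|\log\lambda_{g,s}(p)|}\right\}\in(0,1]\ .$$
The following theorem answers Cawley's question in the non-integer classes $C^r$ with $r<2+\beta(g)$. Theorem \ref{flexibility} is a consequence of it.

\begin{theorem}[Realisation]\label{realisation}
Let $g\in\cT$ and $1<r<3$, $r\neq2$. Suppose that there is $K$ such that
\begin{equation}\label{criterion}
|\Delta^s(R)|+|\Delta^u(R)|\leq K(\diam R)^{r-1}
\end{equation}
for all rectangles of diameter at most one. Then $g$ is $C^1$ conjugate to a $C^r$ diffeomorphism. If $r<2+\beta(g)$, the converse also holds.
\end{theorem}

Let $\nu$ be the Gibbs measure, for $A$, of a H\"older function $\psi$ on $\T$. We call $f\in\cT$ a \emph{realisation} of $\nu$ if $(h_f)_*\nu$ is absolutely continuous. Realisations of class $C^{1+}$ are classified in \cite{Cawley,PRgeom}. We determine how smooth they can be. Put $\Delta_\nu(R)=\sum_k\Box(\psi\circ A^k)(R)$, and recall that the leaves of an Anosov diffeomorphism of $\T$ carry canonical affine parameters (see \S\ref{affine}).

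\begin{theorem}[Gibbs measures]\label{gibbs}
Let $0<\alpha<1$, $\alpha\neq1/2$, and $r=1+2\alpha$. The following statements are equivalent:
\begin{enumerate}
\item $\nu$ has a $C^r$ realisation;
\item there is $K$ with $|\Delta_\nu(R)|\leq K\nu(R)^\alpha$ for all rectangles of diameter at most one;
\item the local stable holonomies of a $C^{1+}$ realisation of $\nu$ are uniformly $C^{1+\alpha}$ in the affine parameters.
\end{enumerate}
\end{theorem}

The canonical model of \cite{PRhr} is built from charts whose overlap maps are the holonomies. Theorem \ref{gibbs} shows that, with a different choice of charts, the exponent $\alpha$ of the holonomies can be doubled for the map itself.

\subsection{Anosov flows}

Gu and Shi \cite{GuShi} have shown that the stable and unstable eigenvalues of transitive $C^{1+}$ Anosov flows on a three-manifold are also independent, within each orbit equivalence class. Here the eigenvalues are the moduli of those of the Poincar\'e return maps, and orbit equivalences preserve the direction of time.

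\begin{theorem}[Rigidity for flows]\label{flows}
Let $X$ and $Y$ be orbit equivalent transitive $C^3$ Anosov flows on closed three-manifolds. Suppose that corresponding closed orbits have the same unstable eigenvalues. Then one of the following holds:
\begin{enumerate}
\item corresponding closed orbits have the same stable eigenvalues;
\item for both flows, the holonomies of the weak stable foliation are M\"obius maps in the affine parameters of the unstable leaves.
\end{enumerate}
\end{theorem}

In case (i), $C^\infty$ flows are smoothly orbit equivalent \cite[Appendix A]{GLR}. In case (ii) the weak stable foliation is transversely projective. By a theorem of Barbot \cite{Barbot}, the flows are then, up to finite covers and orbit equivalence, suspensions or geodesic flows of hyperbolic surfaces. Hence, in every other orbit equivalence class, and in particular on hyperbolic three-manifolds, the unstable eigenvalues alone are a complete invariant. Case (ii) occurs for the quasi-Fuchsian flows of Ghys \cite{Ghys1}, which take their stable and unstable eigenvalues from two different hyperbolic metrics.

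\subsection{Curvature and dissipation}

The sums \eqref{curvsum} are periodic cycle functionals in the sense of Katok and Kononenko \cite{KK}. Their use for smooth rigidity is due to Gogolev and Rodriguez Hertz \cite{GR}. The idea that dissipation makes the contraction rates visible in such quantities comes from \cite{GLR}, where it is implemented by asymptotic expansions along homoclinic orbits.

We work instead at Lebesgue typical points. For a dissipative $C^3$ system the curvature has a derivative with respect to area almost everywhere. If a second $C^3$ system has the same curvature but different geometric measures, this derivative vanishes. We then show that the curvature is a linear combination of the two SRB measures. What remains is an elementary form of Liouville's equation, which yields the projective structures met by Hurder and Katok \cite{HK} and Ghys \cite{Ghys2} in the study of smooth invariant foliations. The realisation theorem is proved by smoothing the charts of \cite{PRhr} one scale at a time, in the spirit of Reifenberg \cite{Reifenberg}.

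We do not describe which functions $\lambda_{f,u}$ occur for $C^3$ maps, and we do not treat proper basic sets. Product horseshoes show that Theorem \ref{rigidity} does not extend to these as it stands. The theorems stated above are proved in \S\ref{proofs}.

\section{Hyperbolic systems}

In this section, we fix notation and recall standard facts. A \emph{system} is either a diffeomorphism in $\cT$ or a transitive $C^3$ Anosov flow on a closed three-manifold.

\subsection{Constants}

The letters $K\geq1$ and $\theta\in(0,1)$ denote constants that may change from line to line. They do not depend upon the rectangles, points, scales or iterates under consideration. We write $a\asymp b$ if $K^{-1}\leq a/b\leq K$.

\subsection{The plane of orbits}

For a diffeomorphism $f$, let $\cO=\R^2$ be the universal cover, and let $\Gamma$ be the group generated by the deck translations and a lift of $f$. For a flow, let $\cO$ be the orbit space of its lift to the universal cover, and let $\Gamma$ be the fundamental group. This orbit space is a plane \cite{Barbot,Fenley}. Local transversals give it a $C^3$ structure preserved by $\Gamma$, and we identify it with $\R^2$ by a $C^3$ diffeomorphism.

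In both cases $\cO$ carries invariant stable and unstable foliations by curves, with tangent line fields $E^s$ and $E^u$. Their holonomies are $C^{1+}$ \cite{PRhol}. For a $C^r$ system, the line fields are $C^{r-1}$ if $1<r<2$, and $C^1$ if $r>2$ \cite{HP,Hasselblatt}.

Until the end of \S\ref{flat} we assume that $\Gamma$ preserves the orientation of $\cO$. This is achieved by passing to $f^2$, or to the orientation cover of the manifold.

\subsection{Rectangles}

We parametrise a rectangle $R\subset\cO$ by $[0,1]^2$, preserving orientation, so that horizontal segments are unstable and vertical segments are stable. The corner $x_{ij}$ is the image of $(i,j)$. Then $\Box V(R)$ does not depend upon the parametrisation, and it is additive when $R$ is cut along a leaf. Let $\ell_u(R)$ and $\ell_s(R)$ be the lengths of the bottom and left sides.

\subsection{Markov partitions}

By \cite{AW,Ratner}, there are finitely many rectangles $R_i\subset\cO$, an irreducible subshift of finite type $\tau:\Theta\to\Theta$, and a \emph{branch} $\gamma_{ij}\in\Gamma$ for each allowed transition, with the following properties:
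\begin{enumerate}
\item $\gamma_{ij}$ maps a subrectangle of $R_i$ of full height onto a subrectangle of $R_j$ of full width;
\item the first subrectangles tile $R_i$ as $j$ varies, and the second tile $R_j$ as $i$ varies;
\item compositions of branches contract $E^s$ and expand $E^u$ exponentially.
\end{enumerate}
For a diffeomorphism, the $R_i$ project to a tiling of $\T$ and the branches are lifts of $f$. For a flow, they represent a Markov family of sections and its return map. A conjugacy or orbit equivalence carries these data to a second system, which is then \emph{marked by the same shift}.

Let $\pi:\Theta\to\bigsqcup R_i$ be the coding map. For $m,n\geq0$, the \emph{cylinder} $C=C_{m,n}(w)$ is the set of words that agree with $w$ in positions $-m,\dots,n$. We identify it with the rectangle $\pi(C)\subset R_{w_0}$. For $-m\leq k\leq n$, the set $\tau^kC$ is again a cylinder, and as a rectangle it is the image of $C$ under an element of $\Gamma$. The corners of $C$ are coded by words $w^{ij}\in C$ such that $w^{ij}_k$ depends only upon $i$ for $k\geq0$, and only upon $j$ for $k\leq0$.

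The H\"older functions
$$\phi^\iota(w)=\log\|D\gamma_{w_0w_1}|E^\iota(\pi w)\|$$
have as periodic sums the logarithms of the eigenvalues. By Liv\v sic's theorem \cite{Bowen}, two systems have the same $\iota$-eigenvalues if, and only if, their functions $\phi^\iota$ are cohomologous.

Write $S_{j,k}\psi=\sum_{j\leq i<k}\psi\circ\tau^i$. Any finite word can be closed up by adding a bounded number of symbols. Hence, for H\"older $\psi$,
\begin{equation}\label{closing}
\text{if all periodic sums of $\psi$ are non-positive, then } S_{0,n}\psi\leq K\ .
\end{equation}

\subsection{Gibbs measures}

We refer to \cite{Bowen} for this subsection. The potentials $\psi^s=\phi^s$ and $\psi^u=-\phi^u$ have pressure zero. Let $\nu^s$ and $\nu^u$ be their Gibbs measures. For $C=C_{m,n}(w)$, bounded distortion and the Gibbs property give
$$\ell_s(C)\asymp e^{S_{-m,0}\psi^s(w)},\qquad \ell_u(C)\asymp e^{S_{0,n}\psi^u(w)},\qquad \nu^\iota(C)\asymp e^{S_{-m,n}\psi^\iota(w)}\ .$$
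Let $\mu$ be the area of the Markov rectangles, regarded as a measure on $\Theta$. Then
\begin{equation}\label{area}
\mu(\tau^kC)\asymp\exp\big(S_{-m,k}\psi^s(w)+S_{k,n}\psi^u(w)\big)\qquad(-m\leq k\leq n)\ .
\end{equation}
In particular,
\begin{equation}\label{ends}
\mu(\tau^{-m}C)\asymp\ell_u(\tau^{-m}C)\asymp\nu^u(C),\qquad \mu(\tau^nC)\asymp\ell_s(\tau^nC)\asymp\nu^s(C)\ .
\end{equation}
By \eqref{area}, $\mu$ and $\nu^u$ induce equivalent measures on futures, and $\mu$ and $\nu^s$ induce equivalent measures on pasts. So $\mu$-almost every word is generic for $\nu^u$ in forward time and for $\nu^s$ in backward time.

If $\nu$ and $\nu'$ are the Gibbs measures of H\"older potentials $\psi$ and $\psi'$ of pressure zero, the variational principle gives
$$D(\nu,\nu'):=\int(\psi-\psi')\,d\nu\geq0\ .$$
Equality holds if, and only if, $\nu=\nu'$, which happens if, and only if, $\psi$ and $\psi'$ are cohomologous. We call a system \emph{dissipative} if $\nu^s\neq\nu^u$, that is, if $\phi^s+\phi^u$ is not a coboundary.

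\subsection{Affine structures}\label{affine}

For two segments $I$ and $J$ of one unstable leaf of a diffeomorphism, the ratio of the lengths of $f^{-n}I$ and $f^{-n}J$ converges. For a flow, we take the same limit in a strong unstable leaf and project it to $\cO$. These limits, the ratio functions of \cite{PRhr}, are the ratios of lengths in an \emph{affine parameter} of the leaf. This parameter is unique up to affine changes, it has a positive H\"older density $\rho$ with respect to arclength, and $\Gamma$ acts by affine maps. Stable leaves are treated in the same way.

The SRB measure induces a $\Gamma$-invariant measure on $\cO$ which, suitably normalised, restricts to $\nu^u$ on the Markov rectangles. We denote it also by $\nu^u$. It is positive on open sets and gives no mass to leaves. In any rectangle, its conditional measures on unstable segments are proportional to affine length \cite{Sinai,BR}.

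\section{Curvature}

In this section, we define the curvature of a rectangle geometrically, and we compare it with area.

\subsection{Curvature of rectangles}

\begin{definition}
Let $H$ be the stable holonomy from the bottom to the top side of a rectangle $R$, and let $H_*$ be the unstable holonomy from its left to its right side. Taking derivatives in affine parameters, we put
$$\Delta^u(R)=\log\frac{H'(x_{00})}{H'(x_{10})}\ ,\qquad\Delta^s(R)=\log\frac{H_*'(x_{01})}{H_*'(x_{00})}\ .$$
\end{definition}

These quantities are continuous in $R$, invariant under $\Gamma$, and additive when $R$ is cut along a leaf.

\begin{lemma}\label{sum}
For every cylinder $C$,
\begin{equation}\label{symbolicsum}
\Delta^\iota(C)=\sum_{k\in\Z}\Box(\phi^\iota\circ\tau^k)(C)\ ,
\end{equation}
where $\Box$ is evaluated on the words $w^{ij}$. For a diffeomorphism, \eqref{curvsum} holds for every rectangle.
\end{lemma}

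\begin{proof}
Let $\dot H$ be the derivative of $H$ with respect to arclength. Forward iteration conjugates $H$ to holonomies over exponentially short distances, whose derivatives tend to one. Hence
\begin{equation}\label{holonomy}
\log\dot H(x_{i0})=\sum_{k\geq0}\big(\phi^u(\tau^kw^{i0})-\phi^u(\tau^kw^{i1})\big)\ .
\end{equation}
Since the branches are affine along leaves, backward iteration gives
$$\log\frac{\rho(x_{1j})}{\rho(x_{0j})}=\sum_{k<0}\big(\phi^u(\tau^kw^{0j})-\phi^u(\tau^kw^{1j})\big)\ .$$
Now $H'=\dot H\cdot(\rho\circ H)/\rho$, and \eqref{symbolicsum} follows for $\iota=u$. Reversing time gives the case $\iota=s$. For a diffeomorphism, the same computation applies to the orbits of the corners of any rectangle.
\end{proof}

For a H\"older coboundary, the series in \eqref{symbolicsum} telescopes to zero. So the curvature
\begin{equation}\label{combination}
\Delta=t_s\Delta^s+t_u\Delta^u\qquad\text{of}\qquad\phi=t_s\phi^s+t_u\phi^u
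\end{equation}
depends only upon the cohomology class of $\phi$.

\subsection{Mixed differences}

The functions $\phi^\iota$ are in general not $C^2$, however smooth the system is. Nevertheless, they have the same mixed differences as a $C^{r-1}$ function. For $2<r\leq3$, put
$$N(R)=\min\{\ell_s(R),\ell_u(R)\}\,\max\{\ell_s(R),\ell_u(R)\}^{r-2}\ .$$

\begin{lemma}\label{mixed}
Suppose that the system is $C^r$, with $2<r\leq3$. Then $|\Box\phi^\iota(R)|\leq KN(R)$ for every cylinder $R=C_{m,n}(w)$ with $n\geq1$. For a diffeomorphism, this holds for all rectangles of bounded diameter.
\end{lemma}

\begin{proof}
By time reversal, it is enough to treat $\phi^u$. Let $a=\ell_u(R)$ and $b=\ell_s(R)$. Since the line fields are $C^1$, the functions $\phi^s$ and $\phi^u$ are Lipschitz on the domain of each branch.

\emph{(i) The position.} Let $x$ denote the identity map of the plane. We claim that
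\begin{equation}\label{position}
|\Box x(R)|\leq Kab\leq KN(R)\ .
\end{equation}
The two stable sides are integral curves of a Lipschitz unit vector field, and they start within $a$ of each other. So their points of equal arclength stay within $Ka$. By the analogue of \eqref{holonomy}, the holonomy between these sides has derivative $1+O(a)$, so their lengths differ by at most $Kab$. Integrating the vector field along both sides gives \eqref{position}.

\emph{(ii) Four points.} Let $\xi$ be a Lipschitz map from the plane to $\R^3$, let $\xi_{ij}=\xi(x_{ij})$, and let $G$ be a $C^{r-1}$ function on $\R^3$. Then
\begin{equation}\label{four}
\Box(G\circ\xi)(R)=DG(\xi_{00})\,\Box\xi(R)+O(N(R))\ .
\end{equation}
Indeed, let $\xi'=\xi_{10}+\xi_{01}-\xi_{00}$. The mixed difference of $G$ over the parallelogram $\xi_{00},\xi_{10},\xi_{01},\xi'$ is $O(N(R))$. The vector $\xi_{11}-\xi'=\Box\xi(R)$ has length at most $K\min\{a,b\}$, and along it $DG$ differs from $DG(\xi_{00})$ by at most $K\max\{a,b\}^{r-2}$.

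\emph{(iii) The unstable direction.} Let $e(x)\in\R$ be a continuous choice of the angle of $E^u(x)$, and take $\xi(x)=(x,e(x))$. For each branch $\gamma$ there are $C^{r-1}$ functions $F$ and $\Psi$, built from $D\gamma$, such that
$$\phi^u=F\circ\xi\qquad\text{and}\qquad e\circ\gamma=\Psi\circ\xi\ .$$
The derivative $q$ of $\Psi$ in the angle variable, evaluated at $\xi(x)$, has modulus $|\det D\gamma(x)|\,e^{-2\phi^u(x)}$. By \eqref{position} and \eqref{four},
\begin{equation}\label{recursion}
|\Box e(\gamma R)|\leq|q|\,|\Box e(R)|+KN(R)\ ,
\end{equation}
where $q$ is evaluated at a corner.

Let $R^k$ be the $k$-th preimage of $R$, for $0\leq k\leq m$, where $m$ is chosen so that $\ell_s(R^m)\asymp1$. For a cylinder we take $R^k=\tau^{-k}R$. Put $\lambda_k=a/\ell_u(R^k)$ and $\sigma_k=b/\ell_s(R^k)$. The product of the factors $|q|$ from $R^k$ to $R$ is comparable to $\sigma_k/\lambda_k$. Since $r-2\leq1$, we have $N(R^k)\leq K\sigma_k^{-1}N(R)$. Since $e$ is Lipschitz,
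$$|\Box e(R^m)|\leq K\ell_u(R^m)\leq KN(R^m)\ .$$
Iterating \eqref{recursion}, we obtain
$$|\Box e(R)|\leq K\sum_{k=0}^m\frac{\sigma_k}{\lambda_k}N(R^k)\leq KN(R)\sum_{k=0}^m\lambda_k^{-1}\leq KN(R)\ .$$
The lemma now follows from \eqref{four} with $G=F$.
\end{proof}

\subsection{Curvature and area}

\begin{lemma}\label{expansion}
Suppose that the system is $C^3$, and let $\Delta$ be as in \eqref{combination}. There is a bounded measurable function $\kappa$ on $\Theta$ such that, for every cylinder $C=C_{m,n}(w)$,
\begin{equation}\label{mainformula}
\Big|\Delta(C)-\sum_{k=-m}^{n-1}\int_{\tau^kC}\kappa\,d\mu\Big|\leq K\big(\nu^s(C)+\nu^u(C)\big)\ .
\end{equation}
In particular,
\begin{equation}\label{upper}
|\Delta(C)|\leq K\sum_{k=-m}^n\mu(\tau^kC)\ .
\end{equation}
\end{lemma}

\begin{proof}
On cylinders with $n\geq1$, the set function $\Box\phi$ is finitely additive. By Lemma \ref{mixed} with $r=3$, it is bounded by $K\mu$. So it extends to a signed measure $\kappa\,d\mu$ with $\kappa$ bounded. For $-m\leq k<n$, the $k$-th term of \eqref{symbolicsum}, with $\phi$ in place of $\phi^\iota$, equals $\Box\phi(\tau^kC)=\int_{\tau^kC}\kappa\,d\mu$.

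For $k\geq n$, the words $\tau^kw^{i0}$ and $\tau^kw^{i1}$ have the same future, and they code points at distance at most $K\theta^{k-n}\ell_s(\tau^nC)$. As $\phi$ is Lipschitz on each branch, \eqref{ends} bounds the sum of these terms by $K\nu^s(C)$. Pairing $w^{0j}$ with $w^{1j}$ bounds the terms with $k<-m$ by $K\nu^u(C)$. This proves \eqref{mainformula}, and \eqref{upper} follows from \eqref{ends}.
\end{proof}

\section{Curvature and geometric measures}

In this section, we show that two different $C^3$ systems can share a curvature only if it is a combination of SRB measures. We consider two $C^3$ systems marked by the same shift, and we distinguish the objects of the second by a tilde.

\begin{proposition}\label{structure}
Suppose that $\phi=t_s\phi^s+t_u\phi^u$ is cohomologous to $t_s\tilde\phi^s+t_u\tilde\phi^u$, and that
\begin{equation}\label{hypotheses}
\nu^s\neq\nu^u\qquad\text{and}\qquad(\nu^s,\nu^u)\neq(\tilde\nu^s,\tilde\nu^u)\ .
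\end{equation}
Then there are constants $c_s$ and $c_u$ such that the curvature of $\phi$ satisfies
$$\Delta(C)=c_s\nu^s(C)+c_u\nu^u(C)$$
for every cylinder $C$. Furthermore, $c_\iota=0$ unless $\nu^\iota$ is one of $\tilde\nu^s$ and $\tilde\nu^u$.
\end{proposition}

We keep these hypotheses throughout the section, and we write $C_n=C_{n,n}(w)$. The two systems have the same curvature, so \eqref{upper} applied to the second one gives
\begin{equation}\label{second}
|\Delta(C_n)|\leq K\sum_{|k|\leq n}\tilde\mu(\tau^kC_n)\ .
\end{equation}

\subsection{Jacobians}

Let $J_k$ be the Jacobian of $\tau^k$ with respect to $\mu$, so that $\mu(\tau^kB)=\int_BJ_k\,d\mu$. By bounded distortion,
\begin{equation}\label{jacobian}
J_k(w)\asymp\frac{\mu(\tau^kC)}{\mu(C)}\qquad\text{for } C=C_{m,n}(w),\ -m\leq k\leq n\ .
\end{equation}
Put $\Sigma_+=\sum_{k\geq0}J_k$ and $\Sigma_-=\sum_{k<0}J_k$. Neither of these is integrable, but their geometric mean is.

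\begin{lemma}\label{integrable}
The function $(\Sigma_+\Sigma_-)^{1/2}$ is $\mu$-integrable. In particular, $\Sigma_+$ and $\Sigma_-$ are finite almost everywhere.
\end{lemma}

\begin{proof}
Let $\psi=(\psi^s+\psi^u)/2$. The equilibrium state of $\psi$ cannot equal both $\nu^s$ and $\nu^u$, so the variational principle shows that $\psi$ has negative pressure. By \eqref{area} and \eqref{jacobian}, summing over the cylinders $C=C_{0,n}(w)$,
$$\int J_n^{1/2}\,d\mu\asymp\sum_C\big(\mu(C)\mu(\tau^nC)\big)^{1/2}\asymp\sum_Ce^{S_{0,n}\psi(w)}\leq K\theta^n\ .$$
For $j\geq0$ and $k\geq1$, we have $J_j=(J_{j+k}\circ\tau^{-k})J_{-k}$. A change of variables gives
$$\int(J_jJ_{-k})^{1/2}\,d\mu=\int(J_{j+k}^{1/2}\circ\tau^{-k})\,J_{-k}\,d\mu=\int J_{j+k}^{1/2}\,d\mu\leq K\theta^{j+k}\ .$$
Finally, $(\Sigma_+\Sigma_-)^{1/2}\leq\sum_{j\geq0,\,k\geq1}(J_jJ_{-k})^{1/2}$.
\end{proof}

\subsection{The derivative of the curvature}

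Let $\kappa$ be given by Lemma \ref{expansion} for the first system, and put $\kappa_k=J_k\cdot(\kappa\circ\tau^k)$.

\begin{lemma}\label{vanishing}
We have $\sum_{k\in\Z}\kappa_k=0$ almost everywhere with respect to $\mu$.
\end{lemma}

\begin{proof}
By \eqref{mainformula}, \eqref{ends} and \eqref{jacobian},
$$\frac{\Delta(C_n)}{\mu(C_n)}=\sum_{k=-n}^{n-1}\frac1{\mu(C_n)}\int_{C_n}\kappa_k\,d\mu+O\big(J_n(w)+J_{-n}(w)\big)\ .$$
For almost every $w$, the $k$-th term tends to $\kappa_k(w)$, by the martingale convergence theorem. It is bounded by $KJ_k(w)$, and $\sum_kJ_k(w)<\infty$. Hence
$$\lim_{n\to\infty}\frac{\Delta(C_n)}{\mu(C_n)}=\sum_{k\in\Z}\kappa_k(w)\ .$$

We now compute the same limit from the second system. By \eqref{area},
$$\log\frac{\tilde\mu(\tau^kC_n)}{\mu(C_n)}=S_{-n,k}\tilde\psi^s(w)+S_{k,n}\tilde\psi^u(w)-S_{-n,0}\psi^s(w)-S_{0,n}\psi^u(w)+O(1)\ .$$
Almost every $w$ is forward generic for $\nu^u$ and backward generic for $\nu^s$. For such a word the right-hand side equals $-nL(k/n)+o(n)$, uniformly in $|k|\leq n$. Here $L$ is affine on $[-1,0]$ and on $[0,1]$, with
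\begin{align*}
L(-1)&=D(\nu^s,\tilde\nu^u)+D(\nu^u,\tilde\nu^u)\ ,\\
L(0)&=D(\nu^s,\tilde\nu^s)+D(\nu^u,\tilde\nu^u)\ ,\\
L(1)&=D(\nu^s,\tilde\nu^s)+D(\nu^u,\tilde\nu^s)\ .
\end{align*}
The first condition in \eqref{hypotheses} gives $L(\pm1)>0$, and the second gives $L(0)>0$. So $L$ has a positive minimum, and \eqref{second} shows that $\Delta(C_n)/\mu(C_n)\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{structure}}

By Lemma \ref{vanishing}, we can define
$$\omega=\sum_{k\geq0}\kappa_k=-\sum_{k<0}\kappa_k\ .$$
The two expressions give $|\omega|\leq K\min\{\Sigma_+,\Sigma_-\}$, so $\omega$ is integrable by Lemma \ref{integrable}. Moreover, $\kappa=\omega-J_1\cdot(\omega\circ\tau)$, and the sum in \eqref{mainformula} telescopes. For a cylinder $C=C_{n,n}(w)$ we get
$$\Big|\Delta(C)-\int_{\tau^{-n}C}\omega\,d\mu+\int_{\tau^nC}\omega\,d\mu\Big|\leq K\big(\nu^s(C)+\nu^u(C)\big)\ .$$
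Fix a cylinder $B$. For large $n$ it is a disjoint union of such cylinders $C$, and adding the inequalities gives
$$|\Delta(B)|\leq\int(1_B\circ\tau^n+1_B\circ\tau^{-n})\,|\omega|\,d\mu+K\big(\nu^s(B)+\nu^u(B)\big)\ .$$
We average over $n$. The averages of $1_B\circ\tau^n$ and $1_B\circ\tau^{-n}$ tend $\mu$-almost everywhere to $\nu^u(B)$ and $\nu^s(B)$. By dominated convergence,
$$|\Delta(B)|\leq\Big(K+\int|\omega|\,d\mu\Big)\big(\nu^s(B)+\nu^u(B)\big)\ .$$
Thus the finitely additive function $\Delta$ extends to a signed measure on $\Theta$ that is absolutely continuous with respect to $\nu^s+\nu^u$. It is shift invariant, because $\Delta$ is $\Gamma$-invariant. As $\nu^s$ and $\nu^u$ are distinct ergodic measures, $\Delta=c_s\nu^s+c_u\nu^u$.

Suppose now that $\nu^\iota$ differs from both $\tilde\nu^s$ and $\tilde\nu^u$, and let $w$ be generic for $\nu^\iota$ in both directions. Uniformly in $|k|\leq n$,
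$$\log\frac{\tilde\mu(\tau^kC_n)}{\nu^\iota(C_n)}=-(n+k)D(\nu^\iota,\tilde\nu^s)-(n-k)D(\nu^\iota,\tilde\nu^u)+o(n)\ .$$
By \eqref{second}, $\Delta(C_n)/\nu^\iota(C_n)\to0$. If $\iota'$ is the other element of $\{s,u\}$, then $\nu^{\iota'}(C_n)/\nu^\iota(C_n)\to0$ as well, since $D(\nu^\iota,\nu^{\iota'})>0$. Hence $c_\iota=0$. \qed

\section{Flat and projective structures}\label{flat}

In this section, we identify the systems whose curvature is a multiple of $\nu^u$.

Every rectangle can be cut into finitely many rectangles, each contained in a $\Gamma$-translate of a Markov rectangle. A subrectangle of a Markov rectangle is a limit of rectangles that are finite unions of cylinders. By additivity, invariance and continuity, an identity $\Delta=c\,\nu^u$ that holds on cylinders therefore holds on all rectangles. This includes the case $c=0$.

\subsection{Flat structures}

\begin{lemma}\label{torus}
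Let $f\in\cT$, and let $\phi$ and $\Delta$ be as in \eqref{combination}.
\begin{enumerate}
\item The sum of $\Delta(R_i)$ over the Markov rectangles is zero.
\item If $\Delta$ vanishes on cylinders, then $\phi$ is cohomologous to a constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Orient the stable foliation of $\T$. For a function $V$ on $\T$, the number $\Box V(R_i)$ is the increment of $V$ along the right side of $R_i$ minus its increment along the left side. As the rectangles tile the torus, the right sides and the left sides cover the same arcs, each once. So $\sum_i\Box V(R_i)=0$, and (i) follows from \eqref{curvsum}.

For (ii) we work in the plane, where each stable leaf meets each unstable leaf exactly once. For $x$ and $y$ on one stable leaf, respectively on one unstable leaf, put
$$P(x,y)=\sum_{k\geq0}\big(\phi(f^kx)-\phi(f^ky)\big),\qquad P(x,y)=\sum_{k<0}\big(\phi(f^ky)-\phi(f^kx)\big)\ .$$
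The sum of $P$ around a rectangle $R$ is $\pm\Delta(R)=0$. Hence there is a continuous function $U$ on the plane with $U(y)-U(x)=P(x,y)$ for all such pairs. In both cases $P(fx,fy)=P(x,y)+\phi(y)-\phi(x)$, so $U\circ f-U-\phi$ is constant.

For $v\in\Z^2$, the difference $U(x+v)-U(x)$ is a constant $\chi(v)$, and $\chi$ is additive. Since $U\circ f-U$ is periodic, $\chi$ is invariant under the action of $f$ on $\Z^2$. This action is hyperbolic, so $\chi=0$ and $U$ is a function on $\T$.
\end{proof}

\subsection{Projective structures}

\begin{lemma}\label{projective}
If $\Delta^u=c\,\nu^u$ on cylinders, then all stable holonomies are M\"obius maps in the affine parameters.
\end{lemma}

\begin{proof}
Take coordinates $(x,y)\in[0,1]^2$ in a rectangle, constant along stable and unstable leaves respectively, such that $x$ is an affine parameter on the bottom side. Let $a_y(x)$ be the affine parameter on the leaf at height $y$, normalised by $a_y(0)=0$ and $a_y'(0)=1$. Thus $a_y$ is the holonomy from the bottom side to that leaf. By \S\ref{affine},
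$$d\nu^u=a_y'(x)\,dx\,d\zeta(y)$$
for a finite measure $\zeta$ with full support and no atoms. We use $t=\zeta[0,y]$ as the vertical coordinate. The identity $\Delta^u=c\,\nu^u$ on $[0,x]\times[0,t]$ then reads
$$-\log a_t'(x)=c\int_0^ta_z(x)\,dz\ .$$
So $a_t'$ is continuously differentiable in $t$, with $\partial_ta_t'=-c\,a_ta_t'$. Integrating in $x$ gives $\partial_ta_t=-c\,a_t^2/2$. Since $a_0(x)=x$, we obtain $a_t(x)=x/(1+ctx/2)$.
\end{proof}

\section{Realisations}

In this section, we prove both parts of Theorem \ref{realisation}. In \S\S\ref{charts}--\ref{smoothstructures} we fix $g\in\cT$ and $1<r<3$, $r\neq2$, and we assume \eqref{criterion}.

\subsection{Orthogonal charts}\label{charts}

Orient the two foliations. For $z\in\T$, normalise the affine parameters of the two leaves through $z$ so that they vanish at $z$ and have derivative one there. Project a point $x$ near $z$ to the unstable leaf of $z$ along its stable leaf, and to the stable leaf of $z$ along its unstable leaf. Let $\Phi_z(x)\in\R^2$ be the pair of affine parameters of the two projections. These are the orthogonal charts of \cite{PRhr}.

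Since the holonomies are $C^{1+}$, the $\Phi_z$ are $C^1$ charts on balls of a fixed radius, with equicontinuous derivatives and a common bi-Lipschitz constant $\Lambda$. Moreover,
\begin{equation}\label{linear}
\Phi_{gz}\circ g\circ\Phi_z^{-1}\ \text{ is linear.}
\end{equation}
For a set $B$ and a scale $\delta$, put $\|V\|_{B,\delta}=\sup_B|V|+\delta\sup_B|DV|$.

\begin{lemma}\label{overlap}
If $\delta$ is small and $d(z,z')\leq\delta$, there is an affine map $L$ with $\|DL\|\leq K$ and
$$\|\Phi_{z'}-L\circ\Phi_z\|_{B(z,\delta),\delta}\leq K\delta^r\ .$$
\end{lemma}

\begin{proof}
The overlap map $\Phi_{z'}\circ\Phi_z^{-1}$ is the product of a stable and an unstable holonomy, written in affine parameters. For $|t|\leq\Lambda\delta$, the logarithm of the derivative of either factor at $t$ differs from its value at $0$ by a curvature of a rectangle of diameter at most $K\delta$. By \eqref{criterion}, this is at most $K\delta^{r-1}$. Take $L$ to be the first-order Taylor polynomial of the overlap map at $0$.
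\end{proof}

\subsection{Smoothing at one scale}

For $V\in C^1(\T)$, put
$$E(V,\delta)=\sup_z\min_P\|V-P\circ\Phi_z\|_{B(z,\delta),\delta}\ ,$$
where $P$ ranges over the polynomials of degree at most two.

\begin{lemma}\label{smoothing}
There are $K_0$ and $q_0>0$ with the following property. For every small $\delta$ and every $V\in C^1(\T)$ with $\sup|DV|\leq M$, there is $V'\in C^1(\T)$ such that
$$\|V'-V\|_{\T,\delta}\leq K_0E(V,\delta)$$
and, for all $0<q\leq q_0$,
$$E(V',q\delta)\leq K_0q^3E(V,\delta)+K_0M\delta^r\ .$$
\end{lemma}

\begin{proof}
Write $E=E(V,\delta)$. Using constant polynomials, we see that $E\leq2M\delta$.

Fix a smooth function $\chi:\R^2\to[0,1]$ equal to one for $|y|\leq1/(8\Lambda)$ and to zero for $|y|\geq1/(4\Lambda)$. Let $\{z_i\}$ be a maximal $\delta/(8\Lambda^2)$-separated subset of $\T$. The functions $\chi_i=\chi(\Phi_{z_i}/\delta)$ vanish outside $B(z_i,\delta/4)$, their supports have bounded overlap, and $\sum\chi_i\geq1$. Choose polynomials $P_i$ attaining the minimum at $z_i$, and define
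$$V'=\frac{\sum_i\chi_i\cdot(P_i\circ\Phi_{z_i})}{\sum_i\chi_i}\ .$$
Since $\|\chi_i\|_{\T,\delta}\leq K$, we have $\|V'-V\|_{\T,\delta}\leq KE$.

Now fix $z$ and let $B=B(z,\delta/4)$. Subtracting a constant, we may assume that $V(z)=0$. On $B$, only the boundedly many indices with $d(z_i,z)\leq\delta/2$ contribute, and we keep only these. For each of them $B\subset B(z_i,\delta)$. Also $|P_i|\leq KM\delta$ on the disc of radius $\delta/\Lambda$ about the origin, so $|D^jP_i|\leq KM\delta^{1-j}$ on discs of radius comparable to $\delta$.

On $B$ we can write $V'=G\big((\Phi_{z_i})_i\big)$, where
$$G\big((y_i)_i\big)=\frac{\sum_i\chi(y_i/\delta)P_i(y_i)}{\sum_i\chi(y_i/\delta)}\ .$$
Where the denominator is at least $1/2$ and all $|y_i|\leq K\delta$, we have $|D^jG|\leq KM\delta^{1-j}$ for $j=1,2$. Let $L_i$ be the affine map given by Lemma \ref{overlap} for $z'=z_i$, and put $W(y)=G\big((L_iy)_i\big)$. Replacing each $\Phi_{z_i}$ by $L_i\circ\Phi_z$ changes the denominator by $O(\delta^{r-1})$. So, for small $\delta$, the function $W$ is smooth on $\Phi_z(B)$, and
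\begin{equation}\label{replace}
\|V'-W\circ\Phi_z\|_{B,\delta}\leq KM\delta^r\ .
\end{equation}

The quadratic polynomials $Q_i=P_i\circ L_i$ satisfy $|V-Q_i\circ\Phi_z|\leq K(E+M\delta^r)$ on $B$. Therefore, on the disc of radius $\delta/(4\Lambda)$,
$$|D^j(Q_i-Q_l)|\leq K(E+M\delta^r)\delta^{-j}\qquad(j\geq0)\ .$$
Fix an index $l$. Then $W-Q_l$ is a combination of the $Q_i-Q_l$ with smooth weights whose $j$-th derivatives are $O(\delta^{-j})$. As $D^3Q_l=0$, it follows that $|D^3W|\leq K(E+M\delta^r)\delta^{-3}$ on that disc.

Let $P$ be the second-order Taylor polynomial of $W$ at $0$. For $q\leq q_0=1/(4\Lambda^2)$, Taylor's theorem gives
$$\|(W-P)\circ\Phi_z\|_{B(z,q\delta),q\delta}\leq Kq^3(E+M\delta^r)\ .$$
Together with \eqref{replace}, this proves the lemma.
\end{proof}

\subsection{Smooth structures}\label{smoothstructures}

Let $\cA$ be the set of functions $V\in C^1(\T)$ with the following property. For every $z$ there is a polynomial $P_z$ of degree less than $r$ such that
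$$|V(x)-P_z(\Phi_z(x))|\leq K\,d(x,z)^r$$
on the domain of $\Phi_z$, where $K$ and the coefficients of $P_z$ are bounded independently of $z$.

\begin{lemma}\label{dense}
The set $\cA$ is dense in $C^1(\T)$.
\end{lemma}

\begin{proof}
Since $r<3$, we can fix $q\leq q_0$ with $K_0q^3\leq q^r/2$. Let $V_0\in C^1(\T)$ and $M=1+\sup|DV_0|$. For small $\delta$, put $\delta_n=q^n\delta$, and let $V_{n+1}$ be obtained from $V_n$ by Lemma \ref{smoothing} at the scale $\delta_n$. Put
$$b=\max\{\delta^{-r}E(V_0,\delta),\,2K_0q^{-r}M\}\ .$$
The equicontinuity of the derivatives of the charts gives $E(V_0,\delta)=o(\delta)$. Hence $b\delta^{r-1}\to0$ as $\delta\to0$.

As long as $\sup|DV_n|\leq M$, Lemma \ref{smoothing} gives inductively
$$E(V_n,\delta_n)\leq b\delta_n^r\qquad\text{and}\qquad\|V_{n+1}-V_n\|_{\T,\delta_n}\leq K_0b\delta_n^r\ .$$
The sum of the $C^1$ norms of the increments is therefore at most $Kb\delta^{r-1}$. For small $\delta$ this is less than one, so the induction never stops. The $V_n$ converge in $C^1$ to a function $V$, which is as close to $V_0$ as we wish.

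We now fix $\delta$ and allow constants to depend upon it. For all $z$ and $n$ there is a quadratic polynomial $P_{z,n}$ with $|V-P_{z,n}\circ\Phi_z|\leq K\delta_n^r$ on $B(z,\delta_n)$. The coefficients of degree $j$ of $P_{z,n+1}-P_{z,n}$ are then $O(\delta_n^{r-j})$. For $j<r$, the coefficients of degree $j$ of $P_{z,n}$ thus converge to bounded limits, with error $O(\delta_n^{r-j})$. For $j>r$, they are $O(\delta_n^{r-j})$. Since $r\neq2$, these are the only cases. The limits define a polynomial $P_z$ with $|V-P_z\circ\Phi_z|\leq K\delta_n^r$ on $B(z,\delta_n)$ for every $n$. Hence $V\in\cA$.
\end{proof}

We use the following converse of Taylor's theorem \cite{Campanato}. Suppose that $r$ is not an integer and that, near every point $y_0$ of a plane domain, a function differs from some polynomial of degree less than $r$ by at most $K|y-y_0|^r$, with uniform constants. Then the function is $C^r$.

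\begin{proposition}\label{sufficient}
If \eqref{criterion} holds, then $g$ is $C^1$ conjugate to a $C^r$ diffeomorphism.
\end{proposition}

\begin{proof}
Embed $\T$ in $\R^4$ as a product of two circles. By Lemma \ref{dense}, we can approximate this embedding in $C^1$ by a map with components in $\cA$. Composing with the smooth retraction onto the product of circles, we obtain a $C^1$ diffeomorphism $Y$ of $\T$ close to the identity. In local lifts,
$$Y(x)=Q_z(\Phi_z(x))+O(d(x,z)^r)\ ,$$
where the $Q_z$ are polynomial maps of degree at most two with uniformly bounded coefficients. Since $r>1$, we have $DQ_z(0)=D(Y\circ\Phi_z^{-1})(0)$, and these linear maps have uniformly bounded inverses. So the $Q_z$ have uniformly smooth local inverses.

Let $T_z$ be the linear map in \eqref{linear}. For $y$ near $Y(z)$,
$$Y\circ g\circ Y^{-1}(y)=Q_{gz}\circ T_z\circ Q_z^{-1}(y)+O(|y-Y(z)|^r)\ .$$
The maps $Q_{gz}\circ T_z\circ Q_z^{-1}$ are uniformly smooth, so we may replace them by their Taylor polynomials of degree less than $r$. By the converse of Taylor's theorem, the diffeomorphism $Y\circ g\circ Y^{-1}$ is $C^r$.
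\end{proof}

\subsection{Curvature of smooth diffeomorphisms}

\begin{proposition}\label{necessary}
If $f\in\cT$ is $C^r$, with $1<r<2+\beta(f)$ and $r\neq2$, then $f$ satisfies \eqref{criterion}.
\end{proposition}

\begin{proof}
Let $\delta=\diam R$, which we may assume to be small. If $r<2$, then $\phi^\iota$ is $(r-1)$-H\"older. Pair the corners along the stable sides for $k\geq0$, and along the unstable sides for $k<0$. This bounds the $k$-th term of \eqref{curvsum} by $K(\theta^{|k|}\delta)^{r-1}$, and the result follows.

Suppose that $r>2$. Let $\lambda_k$ and $\sigma_k$ be the norms of $Df^k$ on $E^u$ and $E^s$ at a corner of $R$. The periodic sums of $\phi^s+\beta(f)\phi^u$ are non-positive. Since $r-2<\beta(f)$, \eqref{closing} gives
$$\sigma_k\lambda_k^{r-2}\leq K\theta^k\qquad(k\geq0)\ .$$
Let $n$ be the first time at which $\delta\lambda_n\geq1$. For $0\leq k\leq n$, bounded distortion gives $\ell_u(f^kR)\leq K\delta\lambda_k$ and $\ell_s(f^kR)\leq K\delta\sigma_k$. By Lemma \ref{mixed},
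$$|\Box(\phi^\iota\circ f^k)(R)|\leq K\delta^{r-1}\sigma_k\lambda_k^{r-2}\leq K\delta^{r-1}\theta^k\ .$$
As $\phi^\iota$ is Lipschitz, the terms with $k>n$ add up to at most
$$K\delta\sigma_n\leq K\delta\sigma_n(\delta\lambda_n)^{r-2}\leq K\delta^{r-1}\ .$$
The terms with $k<0$ are estimated in the same way, using $f^{-1}$.
\end{proof}

\section{Eigenvalues}\label{proofs}

In this section, we deduce the theorems of the Introduction.

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{product}]
We may replace $f$ and $g$ by their squares. The functions $\phi=t_s\phi^s+t_u\phi^u$ and $\tilde\phi=t_s\tilde\phi^s+t_u\tilde\phi^u$ of the two maps are cohomologous. Suppose that the eigenvalues do not all agree, so that $(\nu^s,\nu^u)\neq(\tilde\nu^s,\tilde\nu^u)$. We must show that $\phi$ is cohomologous to a constant.

If neither map is dissipative, then $\phi$ and $\tilde\phi$ are cohomologous to $(t_u-t_s)\phi^u$ and $(t_u-t_s)\tilde\phi^u$. For $t_u\neq t_s$, this would force all the eigenvalues to agree. So $t_u=t_s$, and $\phi$ is a coboundary.

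Otherwise we may assume that $f$ is dissipative. By Proposition \ref{structure}, $\Delta=c_s\nu^s+c_u\nu^u$. By Lemma \ref{torus} (i), $c_s+c_u=0$. Suppose that these constants are non-zero. Then both $\nu^s$ and $\nu^u$ belong to $\{\tilde\nu^s,\tilde\nu^u\}$, and \eqref{hypotheses} leaves only the possibility $\nu^s=\tilde\nu^u$ and $\nu^u=\tilde\nu^s$. In that case $\tilde\phi^u$ is cohomologous to $-\phi^s$, and $\tilde\phi^s$ to $-\phi^u$. So the coboundary $\phi-\tilde\phi$ is cohomologous to $(t_s+t_u)(\phi^s+\phi^u)$, which contradicts the dissipativity of $f$. Hence $\Delta=0$, and Lemma \ref{torus} (ii) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Apply Theorem \ref{product} with $(t_s,t_u)=(0,1)$. If the stable eigenvalues differ, then $\lambda_{f,u}(p)=c^{n(p)}$ for all $p$. Since $-\phi^u$ has pressure zero, $\log c$ is the topological entropy of $A$, and so $\lambda_{f,u}=\lambda_{A,u}$. If they agree, the conjugacy is smooth by \cite{Llave2}.
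\end{proof}

\begin{proof}[Proof of Theorem \ref{flows}]
We may pass to the orientation covers, on which the flows are still transitive. The hypothesis says that $\nu^u=\tilde\nu^u$. If (i) fails, then $\nu^s\neq\tilde\nu^s$, so at least one of these two measures differs from $\nu^u$. Exchanging the flows if necessary, we assume that $\nu^s\neq\nu^u$. Then $\nu^s$ differs from both $\tilde\nu^s$ and $\tilde\nu^u$. Proposition \ref{structure}, with $\phi=\phi^u$, gives $\Delta^u=c_u\nu^u$ on cylinders. The two flows share both sides of this identity, and Lemma \ref{projective} gives (ii).
\end{proof}

\subsection{Realisation and flexibility}

\begin{proof}[Proof of Theorem \ref{realisation}]
The first statement is Proposition \ref{sufficient}. A $C^1$ conjugacy preserves $\beta$ and the curvatures, and it changes diameters by a bounded factor. So the converse follows from Proposition \ref{necessary}.
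\end{proof}

The last two proofs use Cawley's theorem \cite[Theorem $1'$]{Cawley}. It states that, for any two H\"older functions on $\T$ of pressure zero for $A$, there is $g\in\cT$ whose potentials $\psi^s$ and $\psi^u$, pulled back by $h_g$, are cohomologous to the given functions.

\begin{proof}[Proof of Theorem \ref{gibbs}]
Normalise $\psi$ to have pressure zero. By the theorem of Liv\v sic and Sinai \cite{LS}, the realisations of $\nu$ are the maps $g\in\cT$ for which $\psi^s$ and $\psi^u$ are both cohomologous to $\psi$. Such maps exist by Cawley's theorem. For any of them, the invariant density is bounded away from zero and infinity, and
$$\beta(g)=1,\qquad\Delta^s=-\Delta^u=\Delta_\nu,\qquad\nu(R)\asymp\ell_s(R)\ell_u(R)\ .$$
By additivity, the bound one on the diameters in the statement can be replaced by any other.

The quantities $|\Delta_\nu(R)|$ and $\nu(R)$ are invariant under $g$, and every small rectangle has an iterate with $\ell_s\asymp\ell_u$. So (ii) is equivalent to \eqref{criterion} with $r=1+2\alpha$. By Theorem \ref{realisation}, this is equivalent to (i). Every small rectangle also has an iterate with $\ell_s\asymp1$. So (ii) is equivalent to the bound $|\Delta^u(R)|\leq K\ell_u(R)^\alpha$ for all rectangles of bounded diameter. By the definition of $\Delta^u$, this is (iii).
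\end{proof}

\begin{proof}[Proof of Theorem \ref{flexibility}]
We may assume that $r>2$. Choose $\eta<1$ and $r'$ with $2<r'<2+\eta$ and $\eta(r'-1)\geq r-1$. Choose $\eps>0$ with $(1-\eps)/(1+\eps)\geq\eta$. The markings and the line fields depend continuously upon the map in the $C^1$ topology, and $\lambda_{f_0,s}\lambda_{f_0,u}=1$. Hence there is a $C^1$ neighbourhood of $f_0$ in which
\begin{equation}\label{close}
1-\eps\leq\frac{|\log\lambda_{f,\iota}(p)|}{\log\lambda_{f_0,u}(p)}\leq1+\eps\qquad\text{for all $p$ and $\iota$.}
\end{equation}
Let $f_s$ and $f_u$ be $C^3$ maps in this neighbourhood. Then $\beta(f_\iota)\geq\eta$, so by Proposition \ref{necessary} both maps satisfy \eqref{criterion} with the exponent $r'$.

By Cawley's theorem, there is $g\in\cT$ with $\lambda_{g,\iota}=\lambda_{f_\iota,\iota}$ for $\iota=s,u$. It also satisfies \eqref{close}. Let $f$ be either $f_s$ or $f_u$, and let $h=h_f\circ h_g^{-1}$. A leaf segment that reaches unit length after $n$ steps has length comparable to the exponential of a Birkhoff sum of $\psi^s$ or $\psi^u$ with $n$ terms. By \eqref{close}, the functions $\psi^\iota_f\circ h-\eta\psi^\iota_g$ have non-positive periodic sums. So \eqref{closing} shows that $h$ is $\eta$-H\"older along leaves.

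Taking $f=f_\iota$, and recalling that the $\iota$-curvature depends only upon the $\iota$-eigenvalues, we obtain
$$|\Delta^\iota_g(R)|=|\Delta^\iota_{f_\iota}(hR)|\leq K(\diam R)^{\eta(r'-1)}\leq K(\diam R)^{r-1}\ .$$
By Proposition \ref{sufficient}, $g$ is $C^1$ conjugate to a $C^r$ Anosov diffeomorphism, which has the required eigenvalues.
\end{proof}

\end{document}
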